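\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{\textbf{Khintchine's theorem on manifolds without monotonicity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\footnotesize\textbf{Abstract}\end{center}
{\footnotesize Khintchine's theorem on simultaneous approximation is known for nondegenerate submanifolds of $\R^n$ when the approximating function decreases. We remove this assumption from the convergence case for all nondegenerate planar curves and hypersurfaces. In arbitrary codimension we remove it for all nondegenerate analytic manifolds that cannot be projected linearly onto a curve spanning more than $n/2$ dimensions. For hypersurfaces, and for manifolds with no projection onto a planar curve, we also obtain the multiplicative statement, which answers a question of Chow, Srivastava, Technau and Yu in these cases. Finally we prove the divergence case without monotonicity for several classes of manifolds, including all nondegenerate hypersurfaces in $\R^n$ with $n\geq 8$.}

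\section{Introduction}

\textbf{1.1.} For $y\in\R^n$, write $\|y\|$ for the distance from $y$ to $\Z^n$ in the maximum norm. Given $\psi:\mathbb{N}\to[0,\infty)$, a point $x\in\R^n$ is called \emph{$\psi$-approximable} if $\|qx\|<\psi(q)$ for infinitely many $q$. Khintchine proved for decreasing $\psi$ that almost no or almost every point is $\psi$-approximable, according as $\sum\psi(q)^n$ converges or diverges. Gallagher \cite{Ga} showed that for $n\geq2$ this holds for every $\psi$. In particular, the denominators may be restricted to an arbitrary set.

\head{1.2.} Let $M\subset\R^n$ be a $C^\infty$ submanifold of dimension $d$ and codimension $m=n-d\geq1$. It is \emph{nondegenerate at $x$} if the partial derivatives of positive order of a local parametrization span $\R^n$ there. It is \emph{nondegenerate} if this holds at almost every point.

For decreasing $\psi$, Khintchine's theorem is true on every nondegenerate manifold. For planar curves this is due to Beresnevich, Dickinson and Velani \cite{BDV} and to Vaughan and Velani \cite{VV}. In general, the convergence case was proved by Beresnevich and Yang \cite{BY}, and the divergence case by Beresnevich \cite{Be} and by Beresnevich and Datta \cite{BD}. Chow, Srivastava, Technau and Yu \cite{CSTY} established the convergence case for multiplicative approximation, again for decreasing $\psi$.

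\head{1.3.} These results are proved by counting rational points near $M$ with all denominators of a given size at once. Such a count does not show how the points are shared among the denominators, and it leaves the following open.

\head{Problem.} \textsl{Does Khintchine's theorem on nondegenerate manifolds hold for arbitrary $\psi$?}

\medskip
The multiplicative version of the convergence case is asked in \cite[Question 1.11]{CSTY}. The simultaneous convergence case is known under conditions on the second derivatives of $M$, by work of Dodson, Rynne and Vickers \cite{DRV}, of Beresnevich, Vaughan, Velani and Zorin \cite{BVVZ} and of Simmons \cite{Si}. Their conditions exclude curves, and they bound $n$ in terms of $d$. Huang \cite{Hu1} settled the convergence case for the parabola by means of character sums; see \cite{GK} for a quantitative form.

\head{1.4.} We need two definitions.

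\head{Definition.} For $x\in M$, let $w(x)$ be the largest dimension of a space $W$ of linear forms on $\R^n$ with the following property: for all $a,b\in W$, the $2$-form $da\wedge db$ on $M$ vanishes to infinite order at $x$.

\head{Remark.}
\begin{itemize}
\item[(1)] If $M$ is connected and analytic, then $w(x)$ is constant. It is the largest $w$ for which some linear surjection $\R^n\to\R^w$ has rank at most one on $M$.
\item[(2)] The differentials at $x$ of the forms in $W$ span at most a line, so $1\leq w(x)\leq m+1$. For curves $w(x)=n$. Surfaces with $w=1$ exist in every $\R^n$, $n\geq 3$; see (6.4).
\end{itemize}

\head{Definition.} A \emph{target system} consists, for each $q\geq1$, of a point $\theta_q\in\R^n$ and a countable family $\mathcal{B}_q$ of boxes $\theta_q+\prod_i[-\delta_i,\delta_i]$ with $0<\delta_i\leq1$. It is \emph{summable} if $\sum_q\sum_{B\in\mathcal{B}_q}\vol(B)<\infty$. It is \emph{cubical} if all its boxes are cubes, and \emph{stationary} if $\theta_q$ does not depend on $q$. We say that $M$ \emph{avoids} the system if for almost every $x\in M$ there are only finitely many $q$ such that $qx\in B+\Z^n$ for some $B\in\mathcal{B}_q$.

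\head{1.5.} Our main result is the following.

\head{Theorem A.} \textsl{Let $M\subset\R^n$ be nondegenerate, with $n\geq2$.}
\begin{itemize}
\item[(1)] \textsl{If $M$ is a hypersurface, it avoids every summable stationary target system.}
\item[(2)] \textsl{If $w(x)=1$ almost everywhere, $M$ avoids every summable target system.}
\item[(3)] \textsl{If $w(x)\leq n/2$ almost everywhere, $M$ avoids every summable cubical target system.}
\end{itemize}

\head{Corollary.} \textsl{Let $\psi:\mathbb{N}\to[0,\infty)$ be arbitrary and let $\theta\in\R^n$. In each of the three cases, if $\sum\psi(q)^n<\infty$, then $\|qx-\theta\|<\psi(q)$ has only finitely many solutions for almost every $x\in M$. In cases (1) and (2), if $\sum\psi(q)(\log q)^{n-1}<\infty$, the same is true of}
\[\|qx_1-\theta_1\|\cdots\|qx_n-\theta_n\|<\psi(q).\]

Under stronger hypotheses we obtain the whole of Gallagher's theorem, even with moving targets.

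\head{Theorem B.} \textsl{Let $M\subset\R^n$ be nondegenerate of codimension $m$, and assume one of the following:}
\begin{itemize}
\item[(a)] \textsl{$m=1$ and $n\geq8$;}
\item[(b)] \textsl{$n\geq6m(m+1)$;}
\item[(c)] \textsl{at almost every point, the second fundamental form has rank at least $4$ in every normal direction.}
\end{itemize}
\textsl{Let $\psi$ and $\theta_1,\theta_2,\ldots\in\R^n$ be arbitrary. Then $\|qx-\theta_q\|<\psi(q)$ has infinitely many solutions for almost no or almost every $x\in M$, according as $\sum\psi(q)^n$ converges or diverges.}

\medskip
These theorems do not settle the Problem in every case. The convergence case remains open when $m\geq2$ and $w>n/2$, and in particular for curves in $\R^n$ with $n\geq3$. The divergence case for planar curves also remains open.

We follow \cite{BY} in removing a small part of $M$ by quantitative nondivergence, and \cite{SST} in treating the rest by Fourier analysis. The new point is that in dimension at least two, a Diophantine condition on the tangent space alone controls each single denominator. For planar curves we prove a mean square estimate by passing to the dual curve and back, a device used by Huang \cite{Hu2} for first moments. The transfer of overlap estimates by Fourier decay, which gives Theorem B, follows \cite{DRV,CY}.

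Section 2 reduces Theorem A to an estimate for boxes of a fixed shape. Sections 3 and 4 prove this estimate for $d\geq2$ and for planar curves, respectively. Section 5 contains the overlap estimates. In section 6 we deduce the theorems and give examples.

\section{Reduction to boxes of a fixed shape}

\textbf{2.1.} We put $e(t)=e^{2\pi it}$ and $\widehat\mu(\xi)=\int e(\xi\cdot x)\,d\mu(x)$, and $|\cdot|$ is the maximum norm on vectors. We use three standard facts.
\begin{itemize}
\item[(i)] A smooth function vanishes to infinite order at each density point of its zero set. So its zeros of finite order form a null set.
\item[(ii)] For fixed $C$ and all $K\geq1$, there is a nonnegative trigonometric polynomial of degree at most $K$ that is $\geq1$ for $\|y\|\leq C/K$ and has all coefficients $O(1/K)$. One takes a sum of translated Fej\'er kernels.
\item[(iii)] There is a nonnegative Schwartz function $\Phi$ on $\R^d$ such that $\Phi\geq1$ on $[-1,1]^d$ and $\widehat\Phi$ is supported in $[-1,1]^d$.
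\end{itemize}

\head{2.2.} From now on $Q$ is a power of $2$. A \emph{shape} is a tuple $K=(K_1,\ldots,K_n)$ of powers of $2$ with all $K_i\geq1$. We put $\Pi(K)=K_1\cdots K_n$, and we call $K$ \emph{admissible} for $Q$ if $\Pi(K)\leq Q^{1+1/n}$. There are $O((\log 2Q)^n)$ admissible shapes. Let
\[A(q,K,\theta)=\{x\in\R^n:\|qx_i-\theta_i\|\leq1/K_i\text{ for all }i\}.\]

\head{Lemma.} \textsl{Let $\mu$ be a finite measure on $\R^n$ and fix a summable target system. Suppose that, for some $\eta>0$, all large $Q$ and all admissible $K$, there is a set $E=E(Q,K)$ with}
\begin{equation}\label{goal}
\mu(E)\ll Q^{-\eta},\qquad \mu\bigl(A(q,K,\theta_q)\setminus E\bigr)\ll\frac1{\Pi(K)}\quad(Q\leq q<2Q).
\end{equation}
\textsl{Then $\mu$-almost every $x$ hits the targets for only finitely many $q$. If the system is cubical, only shapes with equal entries are needed.}

\head{Proof:} Let $Q\leq q<2Q$ and $B\in\mathcal{B}_q$. Rounding the half-sides of $B$ up to powers of $2$ gives a shape $K$ with $1/\Pi(K)\leq\vol(B)$. If $K$ is not admissible, halve all its entries that exceed $1$, and repeat until it is. In that case we end with $\Pi(K)>2^{-n}Q^{1+1/n}$. These operations enlarge the box and keep equal entries equal. The set $\mathcal{K}_q$ of resulting shapes satisfies
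\[\sum_{K\in\mathcal{K}_q}\frac1{\Pi(K)}\leq\sum_{B\in\mathcal{B}_q}\vol(B)+O\bigl(q^{-1-1/n}(\log2q)^n\bigr),\]
which is summable over $q$. Also $\sum_Q\sum_K\mu(E(Q,K))$ converges. Now apply the Borel--Cantelli lemma to the sets $E(Q,K)$ and to the sets $A(q,K,\theta_q)\setminus E(Q,K)$ with $K\in\mathcal{K}_q$.\done

\section{Tangent spaces of manifolds of dimension at least two}

\textbf{3.1.} In this section a piece of $M$ is written, after a permutation of the coordinates, as a graph $F(t)=(t,f(t))$ over a small ball $U\subset\R^d$. We assume that $M$ is nondegenerate at the point $x_0$ above the centre of $U$, and that $w(x_0)\leq w<n$. For $k\in\R^n$ put
\[L_t(k)=\nabla_t\bigl(k\cdot F(t)\bigr)\in\R^d.\]
The unit sphere and the Grassmannian are compact. So, after shrinking $U$, there are $l\geq1$ and $c>0$ such that the following hold at every $t\in U$.
\begin{itemize}
\item[(N1)] For each unit vector $a$, some component of $L_t(a)$ has a partial derivative of order at most $l$ with absolute value at least $c$.
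\item[(N2)] Each subspace of dimension $w+1$ contains orthonormal vectors $a,b$ for which the same is true of $L_t(a)\wedge L_t(b)$.
\end{itemize}
Given $Q$ and a shape $K$, put $K_*=\max_{i>d}K_i$ and $\Delta=(K_*/Q)^{1/2}$. Let $E$ be the set of $t\in U$ for which there is a nonzero $k\in\Z^n$ with
\[|L_t(k)|\leq\Delta,\qquad |k_i|\leq K_i\quad(i>d).\]

\head{3.2. Lemma.} \textsl{For $Q\leq q<2Q$ and all $\theta\in\R^n$,}
\[\vol\{t\in U\setminus E:F(t)\in A(q,K,\theta)\}\ll1/\Pi(K).\]

\head{Proof:} Cover $U$ by $O(\rho^{-d})$ cubes of side $\rho=(QK_*)^{-1/2}$. Consider a cube that contains a point $t_0\in U\setminus E$, and let $G$ be the affine approximation of $F$ at $t_0$. The first $d$ components of $F$ and $G$ agree. On the cube, the others satisfy
\[q\,|F_i(t)-G_i(t)|\ll q\rho^2\ll1/K_*\leq1/K_i .\]
So $F(t)\in A(q,K,\theta)$ implies $\|qG_i(t)-\theta_i\|\leq C/K_i$ for all $i$. Let $\sum_kc_ke(k\cdot y)$ be the product of the corresponding polynomials from (2.1)(ii). It involves only $k$ with $|k_i|\leq K_i$, and $c_k\ll1/\Pi(K)$. The cube contributes at most
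\begin{multline*}
\int\Phi\Bigl(\frac{t-t_0}{\rho}\Bigr)\sum_kc_k\,e\bigl(k\cdot(qG(t)-\theta)\bigr)\,dt\\
=\rho^d\sum_kc_k\,e\bigl(k\cdot(qF(t_0)-\theta)\bigr)\,\widehat\Phi\bigl(q\rho L_{t_0}(k)\bigr).
\end{multline*}
A nonzero term has $|L_{t_0}(k)|\leq1/(q\rho)\leq\Delta$. Since $t_0\notin E$, only $k=0$ remains, and the contribution is $O(\rho^d/\Pi(K))$.\done

\head{3.3.} To bound the measure of $E$ we use the theorem of Kleinbock and Margulis \cite[Theorem 5.2]{KM}. We need it only for polynomial maps, where its `goodness' hypothesis is automatic \cite[Section 3]{BKM}.

\head{Theorem (Kleinbock--Margulis).} \textsl{Let $h:\R^d\to GL_n(\R)$ have polynomial entries of degree at most $D$, and let $B$ be a ball. Suppose that
\[\sup_{t\in B}|h(t)v_1\wedge\cdots\wedge h(t)v_j|\geq1\]
for all $j$ and all linearly independent $v_1,\ldots,v_j\in\Z^n$. Then the set of $t\in B$ for which $h(t)\Z^n$ has a nonzero vector of norm at most $\lambda$ has measure at most $C\lambda^\alpha\vol(B)$. Here $C,\alpha>0$ depend only on $d$, $n$ and $D$.}

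\head{3.4. Proposition.} \textsl{Let $\kappa=1/n^2$. There is an $\eta>0$ such that $\vol(E)\ll Q^{-\eta}$ whenever}
\begin{equation}\label{shape}
K_*\prod_{i>d}K_i\leq Q^{1-\kappa}\qquad\text{\textsl{and}}\qquad K_*^{2w-1}\leq Q^{1-\kappa}.
\end{equation}

\head{Proof:} We may assume that $Q$ is large. Note that $K_*\leq Q$ and $Q^{-1/2}\leq\Delta\leq1$.

\emph{Step $1$}: We replace $f$ by a polynomial. Put $r=Q^{-\kappa/(4l)}$ and fix an integer $D\geq 8l/\kappa$. Cover $U$ by $O(r^{-d})$ balls $B$ of radius $r$ with centres in $U$. For one such ball, let $\widetilde L_t$ be defined like $L_t$, with $f$ replaced by its Taylor polynomial of degree $D$ at the centre. Then (N1) and (N2) hold for $\widetilde L$ at the centre. On $B$ the first derivatives of $f$ change by $O(r^D)=O(Q^{-2})$. So if $t\in E\cap B$ and $k$ is as in the definition of $E$, then $|\widetilde L_t(k)|\leq\Delta+O(K_*Q^{-2})\leq2\Delta$. Define linear maps by
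\[u(t)k=\bigl(\widetilde L_t(k),k_{d+1},\ldots,k_n\bigr),\qquad h(t)k=\Bigl(\frac{\widetilde L_t(k)}\Delta,\frac{k_{d+1}}{K_{d+1}},\ldots,\frac{k_n}{K_n}\Bigr).\]
The matrix $u(t)$ is unipotent, and it is bounded on $B$ together with its inverse. For $t\in E\cap B$, the lattice $h(t)\Z^n$ has a nonzero vector of norm at most $2$.

\emph{Step $2$}: We bound covolumes from below. Let $v_1,\ldots,v_j\in\Z^n$ be independent, let $W$ be their span and put $\gamma=v_1\wedge\cdots\wedge v_j$. Then $|u(t)\gamma|\gg1$ on $B$. We use that a polynomial of bounded degree has supremum $\gg r^l$ on $B$ if one of its derivatives of order at most $l$ has absolute value at least $c$ at the centre.

Suppose that $j>w$. By (N2) there are orthonormal $a,b\in W$, indices $i_1<i_2\leq d$ and a point $t\in B$ such that the form $\omega=dy_{i_1}\wedge dy_{i_2}$ satisfies $|\omega(u(t)a,u(t)b)|\gg r^l$. In Euclidean norms, the contraction of $u(t)\gamma$ with $\omega$ has norm equal to the norm of $u(t)\gamma$ times that of $\omega|_{u(t)W}$. Hence $u(t)\gamma$ has a Pl\"ucker coordinate of size $\gg r^l$ whose index set contains $i_1$ and $i_2$. It follows that
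\[|h(t)\gamma|\gg r^l\Delta^{-2}\prod_{i>d}K_i^{-1}\geq Q^{-\kappa/4}Q^{\kappa}.\]

Suppose that $j\leq w$. In the same way, (N1) gives a Pl\"ucker coordinate of size $\gg r^l$ whose index set contains an index $\leq d$. This set has at most $w-1$ indices $>d$, so
\[|h(t)\gamma|\gg r^l\Delta^{-1}K_*^{1-w}=r^l\bigl(Q/K_*^{2w-1}\bigr)^{1/2}\geq Q^{-\kappa/4}Q^{\kappa/2}.\]

\emph{Step $3$}: In both cases $\sup_B|h(t)\gamma|\gg Q^{\kappa/4}$. Put $\lambda=Q^{-\kappa/(5n)}$. For large $Q$ the map $\lambda h$ satisfies the hypothesis of (3.3). For $t\in E\cap B$, the lattice $\lambda h(t)\Z^n$ has a nonzero vector of norm at most $2\lambda$. So $\vol(E\cap B)\ll\lambda^\alpha\vol(B)$, and we sum over the balls.\done

\section{A mean square estimate for planar curves}

\textbf{4.1.} Let $f$ be smooth on a compact interval $J$, with $f'$ and $f''$ nowhere zero. Let $\chi\geq0$ be smooth and supported in the interior of $J$, and let $\mu$ be the image of $\chi(t)\,dt$ under $t\mapsto(t,f(t))$. Put
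\[N(q,\delta)=\#\{a\in\Z:a/q\in J,\ \|qf(a/q)\|\leq\delta\}.\]
We use van der Corput's classical bound (see \cite{Hx2}) and Huxley's bound \cite{Hx1}, which holds for every $\varepsilon>0$:
\begin{equation}\label{classical}
N(q,\delta)\ll\delta q+q^{2/3},\qquad\sum_{q\leq R}N(q,\delta)\ll R^{\varepsilon}(\delta R^2+R).
\end{equation}

Let $u=(j,k)\in\Z^2$ with $k>0$. If $jt+kf(t)$ has a critical point $t_u\in J$, let $g(u)$ be the critical value and put $a(u)=\chi(t_u)|kf''(t_u)|^{-1/2}$. Otherwise put $a(u)=g(u)=0$. Then $0\leq a(u)\ll k^{-1/2}$, and $a(u)=0$ unless $|j|\ll k$. The method of stationary phase \cite[Chapter VIII]{St} gives, for $q\geq1$,
\begin{equation}\label{sp}
\widehat\mu(qu)=\zeta\,q^{-1/2}a(u)\,e(qg(u))+O\bigl((q|u|)^{-3/2}\bigr).
\end{equation}
Here $\zeta=e(\pm1/8)$, with the sign of $f''$.

\head{4.2. Lemma.} \textsl{Let $1\leq H\leq Q^{5/6}$. Let $c_u$ be complex numbers with $|c_u|\leq1$, which vanish unless $H\leq k<2H$. Then}
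\[\sum_{Q\leq q<2Q}\Bigl|\sum_uc_u\widehat\mu(qu)\Bigr|^2\ll H^{19/10}.\]

\head{Proof:} For bounded $H$ this follows at once from (\ref{sp}), so let $H$ be large.

\emph{Step $1$}: We shorten the range of $q$. Fix a smooth $\Psi\geq0$, compactly supported in the upper half plane, such that $\Psi(u/H)\geq1$ whenever $H\leq k<2H$ and $a(u)\neq0$. Put $b(u)=\Psi(u/H)a(u)$ and $R=H^{6/5}\leq Q$, and let
\[P=\sum_{\|g(u)-g(u')\|\leq1/R}b(u)b(u'),\qquad S(q)=\sum_ub(u)e(qg(u)).\]
The error terms in (\ref{sp}) add up to $O(H^{1/2}q^{-3/2})$, so they contribute $O(1)$ to the sum in the lemma. The main terms contribute
\[\ll\frac1Q\sum_{q\in\Z}\Phi\Bigl(\frac q{2Q}\Bigr)\Bigl|\sum_uc_ua(u)e(qg(u))\Bigr|^2\ll P.\]
Indeed, by Poisson summation $\sum_q\Phi(q/2Q)e(q\beta)$ is $O(Q)$ and vanishes unless $\|\beta\|\leq1/(2Q)$. Next, $b\geq0$, so (2.1)(ii) gives
\[P\ll\frac1R\sum_{|q|\leq R}|S(q)|^2.\]

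\emph{Step $2$}: We return to the original curve. Clearly $S(0)\ll H^{3/2}$. For $1\leq q\leq R$ we read (\ref{sp}) backwards:
\[\zeta q^{-1/2}S(q)=\int\sum_u\Psi(u/H)\,e(u\cdot qx)\,d\mu(x)+O(H^{1/2}q^{-3/2}).\]
Put $\varepsilon=1/50$ and $\delta=H^{-1+\varepsilon}$. By Poisson summation the integrand is $O(H^2)$, and it is $O(H^{-10})$ unless $\|qx\|\leq\delta$. If $x=(t,f(t))$ lies in the support of $\mu$ and $\|qx\|\leq\delta$, then $t$ is within $\delta/q$ of a fraction $a/q$ counted by $N(q,C\delta)$. Such $x$ therefore have measure $O(\delta N(q,C\delta)/q)$, and
\[S(q)\ll H^{1+\varepsilon}q^{-1/2}N(q,C\delta)+H^{1/2}q^{-1}.\]

\emph{Step $3$}: Since $R\leq\delta^{-3}$, the first bound in (\ref{classical}) gives $N(q,C\delta)\ll q^{2/3}$. The second bound and partial summation then give
\[\sum_{q\leq R}\frac{N(q,C\delta)^2}q\ll\sum_{q\leq R}\frac{N(q,C\delta)}{q^{1/3}}\ll R^\varepsilon(\delta R^{5/3}+R^{2/3})\ll H^{-1+3\varepsilon}R^{5/3}.\]
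We conclude that $P\ll H^3/R+H^{1+5\varepsilon}R^{2/3}\ll H^{9/5+5\varepsilon}=H^{19/10}$.\done

\head{4.3. Proposition.} \textsl{For every $\theta\in\R^2$, the measure $\mu$ satisfies (\ref{goal}) with $\theta_q=\theta$ and $\eta=1/30$.}

\head{Proof:} The curve is a graph over either axis, so we may assume that $K_2\leq K_1$. Admissibility gives $K_2\leq Q^{3/4}$. Majorize the box by a product of two polynomials from (2.1)(ii). The frequencies $(j,0)$ contribute $O(1/\Pi(K))$, because $\chi$ is smooth. Thus
\[\mu(A(q,K,\theta))\ll\frac{1+|T(q)|}{\Pi(K)},\qquad T(q)=\sum_{|j|\leq K_1,\ 0<|k|\leq K_2}c_u\widehat\mu(qu),\]
where $|c_u|\leq1$ and $c_u$ does not depend on $q$. Split the range of $k$ dyadically, and treat negative $k$ by conjugation. Lemma 4.2 and Minkowski's inequality give
\[\sum_{Q\leq q<2Q}|T(q)|^2\ll K_2^{19/10}.\]

Let $E$ be the union of the sets $A(q,K,\theta)$ over those $q\in[Q,2Q)$ with $|T(q)|>1$. The second condition in (\ref{goal}) is then clear, and
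\[\mu(E)\ll\frac1{K_1K_2}\sum_{Q\leq q<2Q}|T(q)|^2\ll K_2^{-1/10}.\]
Finally, (\ref{sp}) gives $T(q)\ll K_2^{3/2}Q^{-1/2}$. So $E$ is empty unless $K_2\gg Q^{1/3}$.\done

\section{Overlap estimates}

\textbf{5.1.} Write $\R^n=\R^p\times\R^{n-p}$, where $p=n$ or $p\leq n-3$. We consider probability measures
\[d\mu(z,y)=d\mu_y(z)\,\varphi(y)\,dy.\]
Here $\varphi$ is a smooth compactly supported probability density, which is absent if $p=n$. The $\mu_y$ are probability measures such that, uniformly in $y$,
\begin{equation}\label{decay}
\widehat{\mu_y}(\xi)\ll(1+|\xi|)^{-\sigma},\qquad\text{where}\quad0<\sigma\leq2,\quad\sigma<p,\quad2p\leq\sigma n.
\end{equation}
These conditions force $n\geq3$. If $p<n$, the measure $\varphi(y)\,dy$ satisfies (\ref{decay}) with $(n-p,2)$ in place of $(p,\sigma)$.

Let $\mathcal{Q}\subset\mathbb{N}$. For $q\in\mathcal{Q}$ take $\theta_q\in\R^n$ and a real number $K_q$ with $1\leq K_q\leq2q^{2/(2n-1)}$. Put
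\[A_q=\{x:\|qx-\theta_q\|\leq1/K_q\},\qquad \nu_q=K_q^{-n}.\]
Note that
\begin{equation}\label{room}
K_q^{n-1}/q\ll q^{-1/(2n-1)}.
\end{equation}
Below, $c_n$ and $C_n$ are positive constants that depend only on $n$. Implied constants may depend on $\mu$.

\head{5.2. Proposition.} \textsl{For large $q\in\mathcal{Q}$ we have $c_n\nu_q\leq\mu(A_q)\leq C_n\nu_q$. If $\sum_{q\in\mathcal{Q}}\nu_q=\infty$, then $\mu(\limsup A_q)\geq c_n$.}

\head{Proof:} \emph{Step $1$}: Bound the indicator function of $\|t\|\leq1/K$ above and below by periodizations of $\beta(Kt)$, for two fixed nonzero bump functions $\beta\geq0$. Take $K=K_q$ and expand in Fourier series. In the integral against $\mu_y$, the nonzero frequencies give a relative error $O(K^{p-\sigma}q^{-\sigma})$. This tends to $0$ by (\ref{decay}) and (\ref{room}). The same holds for the integral over $y$, and the first assertion follows.

\emph{Step $2$}: Fix $q,r\in\mathcal{Q}$ and write $K=K_q$, $L=K_r$ and $Y=\max(qK,rL)$. Put
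\[\Sigma(p,\sigma)=\sum(1+|qk+rk'|)^{-\sigma},\]
where the sum is over the nonzero pairs $(k,k')\in\Z^p\times\Z^p$ with $|k|\leq K$ and $|k'|\leq L$. Use the majorants from (2.1)(ii), and integrate first over $z$ and then over $y$. This gives
\begin{equation}\label{product}
\mu(A_q\cap A_r)\leq C_n\nu_q\nu_r\bigl(1+O(\Sigma(p,\sigma))\bigr)\bigl(1+O(\Sigma(n-p,2))\bigr),
\end{equation}
where the last factor is absent if $p=n$.

Let $Z(X)$ be the number of integer points in the convex set
\[\{(a,b)\in\R^2:|a|\leq K,\ |b|\leq L,\ |qa+rb|\leq X\},\]
whose area is at most $4KLX/Y$. Then
\[\Sigma(p,\sigma)\ll\sum_XX^{-\sigma}\bigl(Z(X)^p-1\bigr),\]
where $X$ runs over the powers of $2$ in $[1,4Y]$. If the integer points are not collinear, their number is at most a constant times the area. Since $\sigma<p$, these $X$ contribute
\[\ll\frac{(KL)^p}{Y^{\sigma}}\leq\Bigl(\frac{K^{2p/\sigma-1}}q\Bigr)^{\sigma/2}\Bigl(\frac{L^{2p/\sigma-1}}r\Bigr)^{\sigma/2}\ll(qr)^{-\eta}\]
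for some $\eta>0$, by (\ref{decay}) and (\ref{room}).

For the other $X$ with $Z(X)>1$, the integer points are multiples of a primitive vector $(u,v)$. The convex sets are nested, so $\pm(u,v)$ does not depend on $X$. Put
\[s=qu+rv,\qquad H=\min(K/|u|,L/|v|)\geq1.\]
For these $X$ we have $X\geq|s|$ and $Z(X)\leq3H$. Hence
\[\Sigma(p,\sigma)\ll(qr)^{-\eta}+H^p(1+|s|)^{-\sigma}.\]
If there is no such $X$, we put $H=s=0$. The same bound holds for $\Sigma(n-p,2)$, with the same $H$ and $s$.

Insert these bounds in (\ref{product}). To the term $\tau=O(H^p(1+|s|)^{-\sigma})$ we apply $\tau\leq1+\tau^{2/\sigma}$, and we recall that $2p/\sigma\leq n$. The result is
\[\mu(A_q\cap A_r)\leq C_n\nu_q\nu_r\Bigl(2+O\bigl((qr)^{-\eta}\bigr)+O\bigl(H^n(1+|s|)^{-2}\bigr)\Bigr).\]

\emph{Step $3$}: We sum over $q,r\leq N$. Let $V=\sum_{q\leq N}\nu_q$, which tends to infinity. If $v=0$, then $H^n(1+|s|)^{-2}\leq K^nq^{-2}\ll q^{-1/2}$, and similarly if $u=0$. These terms and the terms $(qr)^{-\eta}$ contribute $o(V^2)$. If $uv\neq0$, then $H^2\leq KL/|uv|$, and so
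\[\nu_q\nu_rH^n\leq(\nu_q\nu_r)^{1/2}|uv|^{-n/2}.\]
Since $n\geq3$, these terms contribute
\[\ll\sum_{u,v\neq0}|uv|^{-n/2}\sum_{q,r\leq N}\frac{\nu_q+\nu_r}{(1+|qu+rv|)^2}\ll V.\]
Thus $\sum_{q,r\leq N}\mu(A_q\cap A_r)\leq(2C_n+o(1))V^2$. The second assertion now follows from the divergence Borel--Cantelli lemma
\[\mu(\limsup A_q)\geq\limsup_{N\to\infty}\frac{\bigl(\sum_{q\leq N}\mu(A_q)\bigr)^2}{\sum_{q,r\leq N}\mu(A_q\cap A_r)}.\]
\done

\section{Proofs of the theorems and application to multiplicative approximation}

\textbf{6.1.} We first find nondegenerate slices parallel to coordinate subspaces.

\head{Lemma.} \textsl{Let $M$ be nondegenerate. Near almost every point, after a permutation of the coordinates, $M$ consists of the points $(t,f(t,y),y)$, where $t\in\R^e$, $y\in\R^{d-e}$ and:}
\begin{itemize}
\item[(1)] \textsl{$e\leq2m$, and the $t$-derivatives of $(t,f(t,y))$ of orders $1,\ldots,m+1$ span $\R^{e+m}$;}
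\item[(2)] \textsl{if $m=1$, we can take $e=1$ and $\partial^2f/\partial t^2\neq0$.}
\end{itemize}

\head{Proof:} (1) Let $F$ parametrize $M$ as a graph. Order the nonzero multi-indices by degree and then lexicographically. Call $\alpha$ \emph{standard} at a point if $\partial^\alpha F$ is not in the span of the earlier derivatives there. At a nondegenerate point the standard indices form a set $\Gamma$ with $n$ elements. There are countably many possible $\Gamma$. So it suffices to consider a point $t_0$ that belongs to, and is a density point of, the set $Z$ where a given $\Gamma$ occurs.

For $\alpha\notin\Gamma$, write $\partial^\alpha F=\sum_{\beta\in\Gamma}c_\beta\,\partial^\beta F$ near $t_0$. The $c_\beta$ with $\beta>\alpha$ vanish on $Z$, hence to infinite order at $t_0$. Differentiating at $t_0$ shows that $\alpha+e_i\notin\Gamma$ for every $i$. So $\Gamma$, viewed as a set of monomials, contains all nonconstant divisors of its elements.

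Now $\Gamma$ consists of the $d$ variables and $m$ further monomials. These have degree at most $m+1$. Every variable occurring in them occurs in one of degree $2$, so at most $2m$ variables occur. We take these variables as $t$.

(2) Let $(n_1,\ldots,n_n)$ be the unit normal. By (2.1)(i), at almost every point the second fundamental form is nonzero, and $dn_i=0$ for each $i$ with $n_i=0$. For such $i$, the coordinate vector $e_i$ is tangent and lies in the kernel of the form. The tangent space is spanned by these $e_i$ and the vectors
\[v_{ij}=e_i/n_i-e_j/n_j\qquad(n_in_j\neq0).\]
We have $v_{ij}=v_{ik}-v_{jk}$. So by polarization the form would be zero if it vanished on every $v_{ij}$. Hence it is nonzero on some $v_{ij}$, and we take $t=x_i$ and $f=x_j$.\done

\head{6.2. Proof of Theorem A:} It suffices to work in a neighbourhood of almost every point.

\medskip\noindent\fbox{\textbf{Case (1)}}\medskip

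For $n=2$, the curvature is nonzero and the tangent is not parallel to an axis at almost every point. So the result follows from Proposition 4.3 and Lemma 2.2.

For $n>2$ use Lemma 6.1(2), and split each box as $B=B'\times B''\subset\R^2\times\R^{n-2}$. For fixed $y$, put
\[\mathcal{B}_q(y)=\{B':B\in\mathcal{B}_q,\ qy\in B''+\Z^{n-2}\}.\]
This is a stationary target system in the plane. Within a bounded set, the $y$ with $qy\in B''+\Z^{n-2}$ have measure $O(\vol(B''))$. Therefore
\[\int\sum_q\sum_{B'\in\mathcal{B}_q(y)}\vol(B')\,dy\ll\sum_q\sum_{B\in\mathcal{B}_q}\vol(B)<\infty.\]
So the planar system is summable for almost every $y$, and then the curve $t\mapsto(t,f(t,y))$ avoids it. Fubini's theorem finishes this case.

\medskip\noindent\fbox{\textbf{Case (2)}}\medskip

By (2.1)(i), all the forms $dx_i\wedge dx_j$ with $i\neq j$ are nonzero at almost every point of $M$. Near such a point, and for each pair $i,j$, we can write $M$ as a graph over $d$ coordinates that include $x_i$ and $x_j$. Given an admissible shape $K$, use the graph belonging to its two largest entries. Then $K_*$ is at most the second largest entry, so
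\[K_*\prod_{i>d}K_i\leq\frac{\Pi(K)}{\max_iK_i}\leq\Pi(K)^{1-1/n}\leq Q^{1-1/n^2}.\]
This implies both conditions in (\ref{shape}) for $w=1$. Lemma 3.2 and Proposition 3.4 give (\ref{goal}) on a neighbourhood common to these finitely many graphs, and Lemma 2.2 applies.

\medskip\noindent\fbox{\textbf{Case (3)}}\medskip

Here $d\geq2$, because curves have $w(x)=n$. Use any graph and take $w=\lfloor n/2\rfloor$. An admissible shape with equal entries has $K_*^{n-1}\leq Q^{1-1/n^2}$. Since $m+1\leq n-1$ and $2w-1\leq n-1$, this gives (\ref{shape}). We conclude as in case (2).\done

\head{Proof of the Corollary:} The first statement is immediate. For the second we may assume that $q^{-2}\leq\psi(q)\leq1$. Suppose that $y=qx-\theta$ satisfies $\prod_i\|y_i\|<\psi(q)$. For $i<n$, let $\delta_i$ be the least power of $2$ that is at least $\max(\|y_i\|,\psi(q))$. Put
\[\delta_n=\min\bigl(1,\,2^n\psi(q)/(\delta_1\cdots\delta_{n-1})\bigr).\]
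If $\|y_i\|<\psi(q)$ for some $i<n$, then $\delta_n=1$. Otherwise $\delta_i\leq2\|y_i\|$ for all $i<n$. In both cases $\|y_n\|\leq\delta_n$. So the inequality is covered by $O((\log2q)^{n-1})$ boxes with centre $\theta$ and volume $O(\psi(q))$. They form a summable stationary system.\done

\head{6.3. Proof of Theorem B:} Write $M$ locally as a graph, using Lemma 6.1 in cases (a) and (b). Let $\mu$ be the probability measure whose density in the $d$ parameters is a product of fixed bump functions, rescaled to a small cube about a given point. For almost every choice of the point, $\mu$ has the form required in (5.1), with the following data.
\begin{center}
\begin{tabular}{c|c|c}
Case & $p$ & $\sigma$\\ \hline
(a) & $2$ & $1/2$\\
(b) & $e+m\leq3m$ & $1/(m+1)$\\
(c) & $n$ & $2$
\end{tabular}
\end{center}
In (a) and (b) we use that a smooth measure on a manifold of type $l$ has Fourier transform $O(|\xi|^{-1/l})$ \cite[Chapter VIII]{St}. The constant is uniform in $y$. In (c), for each direction of $\xi$ the phase locally either has no critical point or has a nondegenerate Hessian in four suitable variables, and stationary phase gives $O(|\xi|^{-2})$.

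Suppose that $\sum\psi(q)^n$ converges. Take
\[1/K_q=\min\bigl(1,\max(\psi(q),q^{-2/(2n-1)})\bigr).\]
Then $\sum\nu_q$ converges, and the result follows from Proposition 5.2 and the Borel--Cantelli lemma.

Suppose that the series diverges. We may assume that $\psi\leq1$. Let $\mathcal{Q}$ be the set of $q$ with $\psi(q)\geq q^{-2/(2n-1)}$, and put $K_q=2/\psi(q)$. The omitted terms have a finite sum, so $\sum_{q\in\mathcal{Q}}\nu_q=\infty$. Let $Z\subset M$ be the set of points with only finitely many solutions. Proposition 5.2 gives $\mu(Z)\leq1-c_n$ for each of our measures. If $Z$ had positive measure, shrinking the cube to a density point of $Z$ would make $\mu(Z)$ tend to $1$. So $Z$ is a null set.\done

\head{6.4. Example.} For $n\geq3$, consider the surface
\[M=\{(s,st,st^2,\ldots,st^{n-1}):s>0,\ t\in\R\}.\]
Two linear forms restrict to $sP_1(t)$ and $sP_2(t)$, where $P_1,P_2$ are polynomials. The wedge product of their differentials is $s(P_1P_2'-P_1'P_2)\,ds\wedge dt$, which vanishes identically only if the forms are linearly dependent. So $w=1$, and both parts of the Corollary apply. Here the codimension is arbitrary, and the second fundamental form has rank at most one in every normal direction.

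Next, let $M\subset\R^n$ be the Veronese variety parametrized by the nonconstant monomials of degree at most $D$ in $d$ variables, where $d,D\geq2$. Suppose that a linear surjection $\R^n\to\R^w$ has rank one on $M$. Restrict its components to a line in $\R^d$ that is transversal to the fibres at some point. They remain linearly independent modulo constants, so $w\leq D$. Since $n\geq D(D+3)/2\geq2D$, Theorem A(3) applies. Hence the convergence case of Khintchine's theorem holds for arbitrary $\psi$ on every Veronese variety of dimension at least two.

\end{document}
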